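\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,geometry}
\usepackage[round]{natbib}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathsf E}
\renewcommand{\P}{\mathsf P}
\newcommand{\Q}{\mathsf Q}
\newcommand{\D}{\mathcal D}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\roman*)}

\begin{document}

\title{Minimum curvature flow near the extinction time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
How does a convex body disappear under minimum curvature flow? We show that every convex body shrinks to a point, at the parabolic rate and with a universal constant. If the boundary is $C^{1,1}$, the body becomes round in two directions, and in general in no more: after rescaling, a planar section and the corresponding projection approach the unit disc. This holds at all times in $\R^3$, and outside a set of times of logarithmic density zero in higher dimension. In every dimension, some optimal martingale started at the extinction point $x_*$ satisfies $|X(s)-x_*|^2\sim s$ as $s\downarrow0$. We also classify the $C^{1,1}$ self-similar solutions. The $C^2$ ones are the ellipsoids whose two longest axes are equal.

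\bigskip
\textbf{MSC 2020 Classification:} 53E10; 93E20; 60G44; 35J60

\bigskip
\textbf{Keywords:} Curvature flow, Extinction, Self-similar solutions, Stochastic control
\end{abstract}

\section{Introduction and main results}

Let $K\subset\R^d$ be a nonempty compact convex set, or convex body, of dimension at least two. \citet{LR24} discovered that the longest time for which a normalized martingale can be confined to $K$ with probability one is the lifetime of a geometric flow. In this \emph{minimum curvature flow}, the boundary moves inward at half its smallest principal curvature. What does the body look like just before it vanishes? And how does an optimal martingale, which runs through the flow in reverse, leave the last point? In the plane the flow is curve shortening, and the body shrinks to a round point by \citet{GH86}. For mean curvature flow in higher dimension this is the theorem of \citet{Hui84}. We prove counterparts of these theorems for minimum curvature flow, where the outcome turns out to be different.

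The flow arose in mathematical finance, where the lifetime of the simplex is the sharp horizon for relative arbitrage; see \citet{LR21}. The end of the flow describes the first moments of the worst-case market. Little was known about it. For instance, Theorem~1.7 of \citet{LR24} has to assume that the value function is $C^2$ with at most one critical point in each face.

Call a continuous martingale $X$ \emph{normalized} if $\tr\langle X\rangle(s)\equiv s$. For $x\in K$, let $v(x)$ be the largest $t$ such that some normalized martingale started at $x$ stays in $K$ during $[0,t]$ almost surely. A martingale that achieves this is \emph{optimal}. \citet{LR24} show that optimal martingales exist, and that $v$ is upper semicontinuous, quasi-concave, and a viscosity solution of
\begin{equation}\label{pde}
\inf\left\{-\tfrac12 e^\top\nabla^2v\,e\colon |e|=1,\ e^\top\nabla v=0\right\}=1
\end{equation}
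in the interior of $K$. The lifetime and the evolving bodies are
\[
T=T(K)=\max_K v,\qquad K_t=\{x\in K\colon v(x)\ge t\}.
\]
Our first result needs no regularity, and so covers polytopes.

\begin{theorem}\label{T_point}
There is an absolute constant $C$ with the following property. For every convex body of dimension at least two, $v$ has a unique maximizer $x_*$, and $\diam K_t\le C\sqrt{T-t}$ for all $t$ sufficiently close to $T$.
\end{theorem}

The rate is sharp, because a ball of radius $r$ has lifetime $r^2$. We therefore study the rescaled bodies
\[
\widehat K_t=\frac{K_t-x_*}{\sqrt{T-t}}.
\]
The following example shows what can be expected of them. A \emph{plane} is a two-dimensional linear subspace, and $K|H$ denotes the orthogonal projection of $K$ onto a subspace $H$.

\begin{example}\label{E_N}
Let $N\colon\R^d\to[0,\infty)$ be convex and vanish on a plane $P$, so that $N$ is invariant under translations in $P$. For $K=\{|x|^2+N(x)\le1\}$ we have $v(x)=1-|x|^2-N(x)$. The upper bound follows from Jensen's inequality. The lower bound is attained by \emph{rotation in $P$}, the martingale of \citet[Example~1.8]{LR24} that keeps the $P^\perp$-component fixed and satisfies $|X(s)|^2=|x|^2+s$.

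In $\R^3$, let $z$ be the third coordinate. The choice $N=\lambda z^2$ gives an oblate spheroid that never changes shape. The choice $N=|z|$ gives a lens that keeps its edge and flattens to a disc. For $N=z^2(2+\frac14\sin\log|z|)$ the boundary is $C^{1,1}$, and $\widehat K_t$ oscillates forever.
\end{example}

Thus there is no round point theorem, and there need not be a limit shape. What these examples share is a unit disc that is both a section and a projection of $\widehat K_t$. Our main result is that the flow creates such a disc by itself. We say that $I\subset[0,T)$ has \emph{full logarithmic density} if $\{-\log(1-t/T)\colon t\in I\}$ has density one in $\R_+$.

\begin{theorem}\label{T_main}
Let $d\ge3$, and let $K$ be a convex body with nonempty interior and $C^{1,1}$ boundary.
\begin{enumerate}
\item\label{main_1} For $t$ close to $T$, the radii of curvature of $\widehat K_t$ lie between two positive constants that do not depend on $t$.
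\item\label{main_2} There is an optimal martingale started at $x_*$ such that $|X(s)-x_*|^2/s\to1$ almost surely as $s\downarrow0$.
\item\label{main_3} There are a set $I$ of full logarithmic density and planes $P_t$ such that the Hausdorff distances from both $\widehat K_t\cap P_t$ and $\widehat K_t|P_t$ to the unit disc of $P_t$ tend to zero as $t\uparrow T$ in $I$. If $d=3$, one can take $I=[0,T)$.
\end{enumerate}
\end{theorem}

No pinching or strict convexity is assumed. If symmetry prevents the flow from singling out a subspace, the round point reappears. This applies to $\ell^p$-balls with $p\ge2$, and to the Minkowski sum of a ball and a regular simplex or cube.

\begin{corollary}\label{C_sym}
Suppose in addition that $K$ is invariant under a subgroup of $O(d)$ that acts irreducibly. Then $\widehat K_t$ converges to the unit ball as $t\uparrow T$ in $I$. If $d=3$, then $v(x)=T-|x|^2+o(|x|^2)$.
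\end{corollary}

Next, Example~\ref{E_N} contains all $C^{1,1}$ self-similar solutions.

\begin{theorem}\label{T_shrinker}
Let $d\ge3$, and let $L$ be a convex body with nonempty interior and $C^{1,1}$ boundary. Then $L_t=\sqrt{1-t}\,L$ for all $t\in[0,1]$ if and only if
\[
L=\{x\colon |x|^2+N(x)\le1\}
\]
for a convex function $N\ge0$ that is positively homogeneous of degree two and vanishes on a plane. If $\partial L$ is $C^2$, then $N$ is a quadratic form, so $L$ is an ellipsoid whose two longest semi-axes equal one.
\end{theorem}

In particular, if $\widehat K_t$ converges in the setting of Theorem~\ref{T_main}, then for some such $N$,
\[
v(x_*+x)=T-|x|^2-N(x)+o(|x|^2).
\]

\begin{remark}
These results stop short of a full description of extinction in three ways. Without symmetry or convergence, we do not prove that $\widehat K_t$ is asymptotically contained in the unit ball. For $d\ge4$, we do not know whether exceptional times in Theorem~\ref{T_main}\ref{main_3} really occur. Finally, for bodies that are not $C^{1,1}$, such as the simplex itself, we only have Theorem~\ref{T_point}.
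\end{remark}

Let us place the results in the literature. Minimum curvature flow belongs to the family of level set flows in \citet{AS96}. Control and game representations of such flows were developed by \citet{ST03} and \citet{KS06}, and recently by \citet{LSS25} and \citet{GK26}. Round point theorems are known for many smooth, strictly increasing speeds \citep{And94}, and for nonsmooth convex speeds \citep{AHM17}. From the latter work we take the strategy of proving uniform estimates for smooth approximations. These theorems do not apply to the smallest curvature, which is concave, nonsmooth and degenerate. Persistent edges and collapse to discs were found for other speeds by \citet{AMZ13}. We know of no earlier result on the asymptotic shape under minimum curvature flow when $d\ge3$.

The idea behind Theorem~\ref{T_main} is as follows. The ratio of the largest to the smallest curvature cannot increase, but it need not tend to one. We show that whenever it nearly stalls, some nearly optimal martingale is confined to a hyperplane. This is a probabilistic and quantitative relative of the strong maximum principle for tensors of \citet{Ham86}. Projecting onto the hyperplane then costs almost no lifetime, and we can induct on the dimension until we reach curve shortening.

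The paper is organized as follows. Section~\ref{S_level} collects basic facts, and Section~\ref{S_point} proves Theorem~\ref{T_point}. Section~\ref{S_smooth} introduces the smooth approximations and proves Theorem~\ref{T_main}\ref{main_1}. Part~\ref{main_2} is proved in Section~\ref{S_mart}. The dimension reduction is carried out in Section~\ref{S_pinch}, and is used in Section~\ref{S_disc} to prove part~\ref{main_3} and Corollary~\ref{C_sym}. Section~\ref{S_shrinker} proves Theorem~\ref{T_shrinker}.

We close with some conventions. Martingales are continuous and may be defined on any filtered probability space. Bodies converge in the Hausdorff metric. Constants $c,C>0$ may change from line to line. Results of \citet{LR24} are numbered as in the arXiv version of January 2022.

\section{Level sets of the value function}\label{S_level}

From \citet[Proposition~2.2]{LR24} we use the dynamic programming principle and the measurable selection of optimal laws. We also use the following consequence of its proof. Martingales $X^k$ with bounded starting points and $1$-Lipschitz $\tr\langle X^k\rangle$ have tight laws, and if $\tr\langle X^k\rangle(s)\to s$ uniformly, every limit is a normalized martingale.

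\begin{lemma}\label{L_basic}
Let $K$ be a convex body.
\begin{enumerate}
\item\label{basic_1} Let $X$ be a $K$-valued martingale started at $x$, and $\sigma$ a finite stopping time. If $\tr\langle X\rangle(\sigma)+v(X(\sigma))\ge t$ almost surely, then $x\in K_t$.
\item\label{basic_2} The map $K\mapsto K_t$ is increasing and commutes with isometries. Moreover, $(\lambda K)_{\lambda^2t}=\lambda K_t$ and $(K_s)_t=K_{s+t}$. In particular, $T(K_s)=T-s$.
\item\label{basic_3} Let $K$ have nonempty interior and let $t<T$. Then $K_t$ has nonempty interior. If $K^k\to K$ and $t_k\to t$, then $T(K^k)\to T$ and $K^k_{t_k}\to K_t$.
\end{enumerate}
\end{lemma}

\begin{proof}
\ref{basic_1}: Continue $X$ after $\sigma$ by an optimal martingale, and use the trace of the quadratic variation as a new clock.

\ref{basic_2}: Only the last identity needs an argument. By dynamic programming, an optimal martingale from $x\in K_{s+t}$ stays in $K_s$ during $[0,t]$. The converse inclusion follows from \ref{basic_1}.

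\ref{basic_3}: For $\lambda\in(0,1)$ and $y\in K$, we have $(1-\lambda)y+\lambda K\subset K$. Hence $(1-\lambda)K+\lambda K_T\subset K_{\lambda^2T}$, which gives the first claim. Now place the origin in the interior of $K$. Then $\lambda_kK\subset K^k\subset\lambda_k^{-1}K$ with $\lambda_k\to1$, so by \ref{basic_2} it suffices to show that $t\mapsto K_t$ is continuous on $[0,T)$. It is left-continuous by definition. It is right-continuous because $v>t$ in the interior of $K_t$, as one sees by rotating in a small ball.
\end{proof}

For a planar body the flow is curve shortening at half speed, so that
\begin{equation}\label{planar}
\area(K_t)=\area(K)-\pi t,\qquad T(K)=\area(K)/\pi.
\end{equation}
This is known; see \citet[Section~4]{LR21}. It also follows from Lemma~\ref{L_compare} below by approximation.

\section{Shrinking to a point}\label{S_point}

In this section we prove Theorem~\ref{T_point}. The mechanism is that a long thin body loses length while it keeps its width. All constants in this section are absolute.

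\begin{lemma}\label{L_width}
Suppose $m\pm\ell\xi\in K_t$, where $|\xi|=1$, $\ell>0$ and $\ell\ge2\sqrt t$. Then every $y\in K\cap(m+\xi^\perp)$ satisfies $|y-m|\le2\pi(T-t)/\ell$.
\end{lemma}

\begin{proof}
Let $W$ be a scalar Brownian motion, and let $\sigma$ be the minimum of $t$ and its exit time from $(-\ell,\ell)$. The random point
\[
\Xi=m+W(\sigma)\xi+\big(1-|W(\sigma)|/\ell\big)(y-m)
\]
lies in $K$. The martingale $X$ of its conditional expectations has $\tr\langle X\rangle(\sigma)\ge\sigma$, and $X(\sigma)\in K_t$ if $\sigma<t$. By Lemma~\ref{L_basic}\ref{basic_1}, $\E[\Xi]\in K_t$. Since $\E|W(\sigma)|\le\ell/2$, it follows that $(m+y)/2\in K_t$. Thus $K_t$ contains a triangle of area $\ell|y-m|/2$. By \eqref{planar}, this area is at most $\pi(T-t)$.
\end{proof}

\begin{lemma}\label{L_thin}
Suppose $m\pm\ell\xi\in K$ with $|\xi|=1$. If $K\cap(m+\xi^\perp)$ lies within distance $b\in(0,\ell]$ of $m$, then $v(m)\le Cb\diam K$.
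\end{lemma}

\begin{proof}
Take $m=0$. Let the height $\xi^\top x$ range over $[-\ell_1,\ell_2]$ on $K$. We may assume $\ell\le\ell_1\le\ell_2$. Choose points $x_-,x_+\in K$ of heights $-\ell_1$ and $\ell_2$, and define the linear map $U(x)=x-(\xi^\top x)x_+/\ell_2$. It fixes $\xi^\perp$ pointwise and annihilates $x_+$.

If $x\in K$ has height $-h\le0$, the segment from $x$ to $x_+$ meets $\xi^\perp$ at $\ell_2U(x)/(\ell_2+h)$. Hence $|U(x)|\le2b$. Taking $x=-\ell\xi$ gives $|x_+|/\ell_2\le3$. If $x\in K$ has height $h\in[0,\ell_1]$, the segment from $x$ to $x_-$ meets $\xi^\perp$ at $(\ell_1U(x)+hU(x_-))/(\ell_1+h)$. Hence $|U(x)|\le4b$.

Let $t=v(0)>0$, let $X$ be optimal from $0$, and set $Y=\xi^\top X$. Then
\[
t\le18\langle Y\rangle(t)+2\tr\langle U(X)\rangle(t).
\]
Write $Y=W(\langle Y\rangle)$ for a Brownian motion $W$. Let $\Gamma$ be the event that $W$ leaves $(-\ell_1,\ell_1)$ through the left endpoint before time $t/36$. Then $\P(\Gamma)\ge c\exp(-C\ell_1^2/t)$. Let $\sigma$ be the minimum of $t$ and the time when $Y$ hits $\ell_1$. Since $Y\ge-\ell_1$ on $[0,t]$, almost surely on $\Gamma$ we have $\langle Y\rangle(t)\le t/36$ and $\sigma=t$. Thus $\tr\langle U(X)\rangle(\sigma)\ge t/4$ on $\Gamma$.

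On the other hand, $|U(X)|\le4b$ up to time $\sigma$. From any stopping time onward, the conditional expectation of the remaining quadratic variation is therefore at most $16b^2$. Repeated use of Markov's inequality gives $\P(\tr\langle U(X)\rangle(\sigma)\ge32kb^2)\le2^{-k}$ for $k\in\mathbb N$. Comparing the two bounds, we get $t/b^2\le C(1+\ell_1^2/t)$. Since $b\le\ell_1$, this yields $t\le Cb\ell_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T_point}]
Define $\phi(K)=(\diam K)^2/T(K)$. Fix $\varepsilon\in(0,1/2]$, let $t=(1-\varepsilon)T$, and let $m\pm\ell\xi$ be the endpoints of a diameter of $K_t$. If $\ell^2\le4T$, then $\phi(K_t)\le16/\varepsilon$. Otherwise Lemma~\ref{L_width} shows that Lemma~\ref{L_thin} applies with $b=2\pi\varepsilon T/\ell\le\ell$. As $v(m)\ge T/2$, we get $\diam K_t\le C_1\varepsilon\diam K$, and so $\phi(K_t)\le C_1^2\varepsilon\phi(K)$.

Choose $\varepsilon$ with $C_1^2\varepsilon\le1/2$. In both cases $\phi(K_t)\le\max\{16/\varepsilon,\phi(K)/2\}$. Iterating, we find $\phi(K_t)\le16/\varepsilon$ whenever $T-t=\varepsilon^jT$ with $j$ large. Hence $\phi(K_t)\le16/\varepsilon^2$ for all $t<T$ close to $T$. In particular, $K_T$ is a single point.
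\end{proof}

\section{Smooth approximations}\label{S_smooth}

We now approximate the flow by smooth flows, each of which carries an explicit, nearly optimal martingale. We then derive curvature bounds that are uniform in the approximation.

Write $n=d-1$. A body is \emph{smooth} if its boundary is a $C^\infty$ hypersurface with positive principal curvatures $\kappa_1,\ldots,\kappa_n$. For $p\ge1$, set
\[
f=\Big(\sum_i\kappa_i^{-p}\Big)^{-1/p},\qquad c_p=n^{-1/p}.
\]
This speed is concave, strictly increasing, and homogeneous of degree one. For $n\ge2$ it vanishes on the boundary of the positive cone. By \citet{And94}, or \citet{GH86} if $d=2$, each smooth body $K$ generates smooth bodies $K^p_t$, $0\le t<T_p$, whose boundaries $M_t$ move inward with speed $f/2$ and shrink to a point. We call this a \emph{smooth flow}.

Let $\nu$ be the outer normal, $A$ the shape operator, and $a$ the derivative of $f$ with respect to $A$. We regard $A$ and $a$ as $d\times d$ matrices that annihilate $\nu$. They commute, and $a$ has eigenvalues $a_i=(f/\kappa_i)^{p+1}$. Since the numbers $(f/\kappa_i)^p$ sum to one,
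\begin{equation}\label{algebra}
c_p\kappa_{\min}\le f\le\kappa_{\min},\quad \tr(aA)=f,\quad c_p\le\tr a\le1,\quad q:=\tr(aA^2)\ge f^2.
\end{equation}
Let $\nabla$ be the covariant derivative on $M_t$. Let $\nabla_t$ be the time derivative along normal trajectories, taken for tensors in a parallel orthonormal frame. Set $\D=\nabla_t-\frac12a^{ij}\nabla_i\nabla_j$ and $h_y=(x-y)^\top\nu$. The evolution equations of \citet[Section~3]{And94} read
\begin{equation}\label{evolution}
\D f=\tfrac q2f,\quad \D\nu=\tfrac q2\nu,\quad \D h_y=\tfrac q2h_y-f,\quad \D A=\tfrac q2A+\tfrac12\ddot f(\nabla A,\nabla A).
\end{equation}
The last term is negative semidefinite by concavity. Note that $J_y=h_y+tf$ satisfies $\D J_y=\frac q2J_y$.

\subsection{The associated martingale}

The hypersurfaces $M_t$ foliate $K$ minus a point, so $\nu$, $A$, $f$, $a$ and $a^{1/2}$ are smooth functions there. Given $x\in M_t$ and a unit tangent vector $\xi(0)$ at $x$, consider on $[0,t]$ the strong solution of
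\begin{equation}\label{sde}
dX=a^{1/2}dW,\quad X(0)=x,\qquad d\xi=-\nu\,\xi^\top\!\circ d\nu.
\end{equation}
Here $W$ is a $d$-dimensional Brownian motion, $\circ$ denotes the Stratonovich differential, and all coefficients are evaluated at $X$. Define $\Pi(s)=\exp(\frac12\int_0^sq\,dr)$.

\begin{lemma}\label{L_diffusion}
We have $X(s)\in M_{t-s}$. The processes $\Pi f$, $\Pi\nu$ and $\Pi J_y$ are martingales. The process $\Pi\,\xi^\top A\xi$ is a submartingale with drift $-\frac12\Pi\ddot f(\nabla_\xi A,\nabla_\xi A)$.
\end{lemma}

\begin{proof}
On tangent vectors, the Euclidean Hessian of a function $\varphi$ equals $\nabla^2\varphi+A\,\partial_\nu\varphi$. Moreover, $\nabla_t=-\frac12f\partial_\nu$. Since $\tr(aA)=f$, the generator of $X$ is $-\D$. The function that equals $t$ on $M_t$ thus has drift $-1$ along $X$, and it has no martingale part because $a\nu=0$. This proves the first claim.

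The equation for $\xi$ is parallel transport for the connection that $\R^d$ induces on the bundle $\nu^\perp$. The tangential and time components of this connection are $\nabla$ and $\nabla_t$. The same computation therefore shows that $\xi^\top A\xi$ has drift $-(\D A)(\xi,\xi)$. Now apply \eqref{evolution}.
\end{proof}

\begin{lemma}\label{L_compare}
If $K$ is smooth, then $K_t\subset K^p_t\subset K_{c_pt}$ for $t<T_p$. Consequently $T\le T_p\le T/c_p$.
\end{lemma}

\begin{proof}
The martingale in \eqref{sde} has $\tr\langle X\rangle(t)\ge c_pt$. This gives $M_t\subset K_{c_pt}$, and the second inclusion follows by convexity.

For the first, let $\rho(x,s)=\dist(x,K^p_{t-s})$. The function $\rho^3$ is $C^2$. Where $\rho>0$, we have $\partial_s\rho=-f/2$, and the smallest eigenvalue of the Hessian of $\rho^3$ is $3\rho^2\kappa/(1+\rho\kappa)$. Here $f$ and $\kappa=\kappa_{\min}$ are evaluated at the nearest point. Along any normalized martingale, the drift of $\rho^3$ is therefore at least $-\frac32\kappa^2\rho^3\ge-C\rho^3$. If $X$ is optimal from $x\in K_t$, then $e^{Cs}\rho(X(s),s)^3$ is a nonnegative submartingale that vanishes at $s=t$. Thus $x\in K^p_t$.
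\end{proof}

Suppose $K$ has nonempty interior, $K^k\to K$ are smooth, and $p_k\to\infty$. By Lemmas~\ref{L_basic}\ref{basic_3} and~\ref{L_compare}, the smooth flows and their lifetimes converge to those of $K$. We refer to them as \emph{approximating flows}.

\begin{lemma}\label{L_proj}
Let $K$ have nonempty interior and let $\dim H\ge2$. Then $T(K|H)\le T(K)$, and $(K|H)_t\subset K_t|H$ for $t<T(K|H)$. In particular, for every plane $P$ and $t<T$,
\begin{equation}\label{area}
\area(K|P)-\pi t\le\area(K_t|P)\le\pi(T-t).
\end{equation}
\end{lemma}

\begin{proof}
Let $\Sigma\colon K|H\to K$ be a Borel right inverse of the projection. Let $Y$ be a $K|H$-valued martingale in a Brownian filtration. The conditional expectations of $\Sigma(Y(t))$ form a continuous $K$-valued martingale that projects to $Y$, and so has at least as much quadratic variation. Hence
\begin{equation}\label{lift}
\tr\langle Y\rangle(t)\ge t'\ \text{a.s.}\quad\Longrightarrow\quad\E[\Sigma(Y(t))]\in K_{t'}.
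\end{equation}
Apply this to the martingales \eqref{sde} of approximating flows in $H$ that start from subsets of $K|H$, and pass to the limit. Then \eqref{area} follows from \eqref{planar}.
\end{proof}

\subsection{Curvature bounds}

We say that a body with support function $h$ has \emph{radii of curvature in $[r,R]$} if $h-r|\cdot|$ and $R|\cdot|-h$ are convex. For smooth bodies this has the usual meaning. A ball of radius $r$ then rolls freely inside the body, and the body fits in a ball of radius $R$; see \citet[Section~3.2]{Sch14}. A body is \emph{$\Lambda$-regular} if its radii lie in $[r,\Lambda r]$ for some $r>0$. In that case they lie in $[\sqrt T/\Lambda,\Lambda\sqrt T]$.

Bounds on the radii are preserved by limits, by projections, and by averaging $h$ over rotations. Such averaging shows that a $\Lambda$-regular body is a limit of smooth $\Lambda$-regular bodies.

We need the speed bound of \citet{Tso85}. If $K^p_t$ contains a ball of radius $\rho$, then on $M_t$,
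\begin{equation}\label{tso}
f\le\diam(K^p_t)\max\Big\{\frac8{\rho^2},\ \frac2\rho\max_{M_0}f\Big\}.
\end{equation}
Indeed, let $y$ be the center of the ball and set $\chi=f/(h_y-\rho/2)$ on $[0,t]$. At a spatial maximum of $\chi$, \eqref{algebra} and \eqref{evolution} give $\partial_t\chi\le\chi^2(1-\rho^2\chi/8)$.

\begin{lemma}\label{L_regular}
There is $\Lambda'=\Lambda'(d,\Lambda)$ such that, if $K$ is $\Lambda$-regular, then $K_t$ is $\Lambda'$-regular for all $t<T$. If $K$ is also smooth, the same holds for $K^p_t$, for all $p$ and $t<T_p$.
\end{lemma}

\begin{proof}
By approximation it suffices to treat smooth flows. Let $\bar\kappa(x)$ be the curvature of the largest ball in $K^p_t$ that touches $M_t$ at $x$. For concave speeds, $\max_{M_t}\bar\kappa/f$ is nonincreasing in $t$; see \citet[Corollary~3]{ALM13}. Hence $\kappa_{\max}\le\bar\kappa\le n\Lambda f$ at all times.

Let $\rho$ be the inradius of $K^p_t$. Since $\bar\kappa\ge1/\rho$, we get $\kappa_{\min}\ge f\ge1/(n\Lambda\rho)$, and so $\diam K^p_t\le2n\Lambda\rho$. Also $\max_{M_0}f\le\Lambda/\rho$. Now \eqref{tso} gives $f\le C/\rho$, whence $\kappa_{\max}\le C/\rho$.
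\end{proof}

\begin{lemma}\label{L_C11}
If $K$ has nonempty interior and $C^{1,1}$ boundary, then $x_*$ is an interior point, and $K_{t_0}$ is $\Lambda$-regular for some $t_0<T$ and some $\Lambda$.
\end{lemma}

\begin{proof}
The hypothesis means that $K=K'+B_\varepsilon$ for a convex body $K'$ and a centered ball $B_\varepsilon$. Let $x\in\partial K$ have outer normal $\nu$. An optimal martingale $X$ from $x$ stays in the supporting hyperplane until time $v(x)$, so $X-\varepsilon\nu$ stays in $K'$. Starting at $x-\varepsilon\nu$, we can first rotate in a ball of radius $\varepsilon$ for time $\varepsilon^2$, and then add the increments of $X$. Thus $v\le T-\varepsilon^2$ on $\partial K$.

Fix $t_0\in(T-\varepsilon^2,T)$. For some $\delta>0$, the body $K_{t_0}$ contains a ball of radius $2\delta$ and has distance at least $2\delta$ from $\partial K$. Take approximating flows whose initial curvatures are at most $1/\varepsilon$. Along the sequence, \eqref{tso} eventually gives $f\le C$ on $M_{t_0}$.

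By Lemma~\ref{L_diffusion}, $J_y\ge0$ for every $y$ in the initial body. Taking $y=x+\delta\nu$ gives $t_0f\ge\delta$ at $x\in M_{t_0}$. Next, let $y$ be the center of a ball of radius $\varepsilon$ in the initial body. Then $\kappa_{\max}\le J_y/\varepsilon^2$ on $M_0$, and Lemma~\ref{L_diffusion} propagates this inequality to $M_{t_0}$. The curvatures of $M_{t_0}$ thus lie between two positive constants, uniformly along the sequence.
\end{proof}

Lemmas~\ref{L_regular} and~\ref{L_C11} prove Theorem~\ref{T_main}\ref{main_1}. In the remaining parts of that theorem we may replace $K$ by $K_{t_0}$, and so assume that $K$ is $\Lambda$-regular.

\section{The optimal martingale at small times}\label{S_mart}

The goal of this section is to prove Theorem~\ref{T_main}\ref{main_2}. Let $d\ge3$. Consider a smooth flow that starts from a $\Lambda$-regular body, scaled and translated so that it vanishes at the origin at time $T_p=1$. Constants depend only on $d$ and $\Lambda$.

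Run \eqref{sde} on the time interval $[s_0,1]$, where $s_0=1/p$, from a point of $M_{1-s_0}$. Then $X(s)\in M_{1-s}$, and Lemma~\ref{L_regular} gives $|X(s)|+1/f\le C\sqrt s$. Let $\Q$ be the law whose density process is the martingale $\Pi f$, normalized to start at one. Under $\Q$, the process $W^\Q=W-\int g\,ds$ is a Brownian motion, where $g=a^{1/2}\nabla\log f$.

\begin{lemma}\label{L_entropy}
We have $\E_\Q\int_{s_0}^1|g|^2ds\le C$. In particular, the relative entropy of $\Q$ with respect to the original law is bounded.
\end{lemma}

\begin{proof}
Set $S=A/f$, so that $I\preceq S\preceq CI$ on $\nu^\perp$. By Lemma~\ref{L_diffusion}, in a parallel frame $S$ has $\Q$-drift $G=-\ddot f(\nabla A,\nabla A)/(2f)\succeq0$. The $\Q$-drift of the bounded process $|S|^2/2$ is therefore at least
\begin{equation}\label{drift}
\tr G+\frac12\sum_ka_k|\nabla_kS|^2,
\end{equation}
where we use a basis of principal directions. It suffices to bound $|g|^2$ by a multiple of \eqref{drift}. As in \citet{Hui84}, this comes from the Codazzi equations.

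By concavity and the formula for the second derivative of a function of eigenvalues \citep[equation~(2.23)]{And94}, every symmetric matrix $B$ satisfies
\[
-\ddot f(B,B)\ge\sum_{j\ne k}\frac{a_k-a_j}{\kappa_j-\kappa_k}B_{jk}^2.
\]
Since $a_i=(f/\kappa_i)^{p+1}$, each quotient is at least $\max\{a_j,a_k\}/\kappa_{\max}$. For equal curvatures it is understood as a limit. Taking $B=\nabla_jA$ and using $\nabla_jA_{jk}=\nabla_kA_{jj}$, we get
\[
\tr G\ge\frac1{f\kappa_{\max}}\sum_{j\ne k}a_k(\nabla_kA_{jj})^2.
\]
For each $k$ choose some $j\ne k$, which is possible because $n\ge2$. We have $S_{jj}\nabla_k\log f=\nabla_kA_{jj}/f-\nabla_kS_{jj}$ and $S_{jj}\ge1$. Square this identity, multiply by $a_k$, and sum over $k$ to obtain the required bound.
\end{proof}

\begin{lemma}\label{L_dyadic}
We have $\sum_s s^{-2}\,\E_\Q\sup_{s_0\le r\le s}(|X(r)|^2-r)^2\le C$, where the sum runs over $s=2^{-j}\in[s_0,1]$.
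\end{lemma}

\begin{proof}
Define $\gamma(s)=\E_\Q\int_{s_0}^sr^{1/2}|g|^2dr$ and $R=X-\nu/f$. By Lemma~\ref{L_diffusion}, $\nu/f$ is a $\Q$-martingale. Hence
\[
dR=(I-S)a^{1/2}dW^\Q+\frac\nu f\,g^\top dW^\Q+a^{1/2}g\,ds.
\]
With $\mu_i=\kappa_i/f-1$, we have $|(I-S)a^{1/2}|^2=\sum_i\mu_i^2(1+\mu_i)^{-p-1}\le2n/p^2$. The It\^o isometry and the Cauchy--Schwarz inequality give
\[
\E_\Q|R(s)|^2\le C\big(s_0+s/p^2+s^{1/2}\gamma(s)\big).
\]
Since $a\nu=0$, we also have
\[
d(|X|^2-s)=2R^\top a^{1/2}(dW^\Q+g\,ds)-(1-\tr a)\,ds.
\]
Here $|R(s)|\le C\sqrt s$ and $0\le1-\tr a\le C/p$. Doob's inequality and the Cauchy--Schwarz inequality now yield
\[
s^{-2}\,\E_\Q\sup_{s_0\le r\le s}(|X(r)|^2-r)^2\le C\big(s_0/s+p^{-2}+s^{-1/2}\gamma(s)\big).
\]
There are at most $1+\log_2p$ terms in the sum. Moreover, $\sum_ss^{-1/2}\gamma(s)\le C\,\E_\Q\int_{s_0}^1|g|^2dr$, which is bounded by Lemma~\ref{L_entropy}.
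\end{proof}

\begin{proof}[Proof of Theorem~\ref{T_main}\ref{main_2}]
Assume that $K$ is $\Lambda$-regular with $T=1$ and $x_*=0$. The extinction points of approximating flows converge to $x_*$, so we may normalize these flows as above. Let $\P_k$ and $\Q_k$ be the two laws of $X$ for the $k$th flow, with $X$ kept constant on $[0,s_0]$.

Along a subsequence, $\P_k$ converges to the law $\P$ of a normalized martingale that starts at $0$ and stays in $K$ during $[0,1]$. Thus $\P$ is optimal. By the entropy bound, the $\Q_k$ are tight as well. By lower semicontinuity of relative entropy, any limit $\Q$ is absolutely continuous with respect to $\P$. Lemma~\ref{L_dyadic} and Fatou's lemma show that the event
\[
\Gamma=\big\{|X(s)|^2/s\to1\text{ as }s\downarrow0\big\}
\]
has $\Q(\Gamma)=1$. Hence $\P(\Gamma)>0$. Since $\Gamma$ belongs to the germ $\sigma$-algebra at time zero, $X$ remains a normalized martingale under $\P(\,\cdot\mid\Gamma)$. This is the required law.
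\end{proof}

\section{Pinching and projections}\label{S_pinch}

We now show that almost all of the remaining lifetime is eventually accounted for by a planar projection. For a smooth flow, define the pinching
\[
\mu(t)=\max_{M_t}\kappa_{\max}/f-1\ge0.
\]
Start \eqref{sde} at a point of $M_t$ and in a direction where the maximum is attained. Let $\theta=\Pi f/f(x)$, a positive martingale with mean one. Lemma~\ref{L_diffusion} gives
\begin{equation}\label{pinch}
\mu(t)\le\E\big[\theta(s)\big(\xi^\top A\xi/f-1\big)(s)\big]\le\mu(t-s),\qquad 0\le s\le t.
\end{equation}
In particular, $\mu$ is nonincreasing. Call a body $K$ \emph{$\delta$-flat} if $T(K|H)\ge(1-2\delta)T(K)$ for some hyperplane $H$. The next lemma is the key step.

\begin{lemma}\label{L_stall}
Let $d\ge3$, $\Lambda\ge1$ and $\delta\in(0,1/2)$. There are $\eta>0$ and $p_0$ with the following property. If $p\ge p_0$, all bodies $K^p_t$ of a smooth flow are $\Lambda$-regular, and $\mu(0)-\mu((1-\delta)T_p)\le\eta$, then $K$ is $\delta$-flat.
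\end{lemma}

\begin{proof}
Scale so that $T_p=1$. Suppose first that $\mu(0)\le\delta$. Let $P$ be any plane, and let $h(\vartheta,t)$ be the support function of $K^p_t|P$. Since $h_{\vartheta\vartheta}+h\ge1/\kappa_{\max}$,
\[
\frac d{dt}\area(K^p_t|P)=-\frac12\int_0^{2\pi}f\,(h_{\vartheta\vartheta}+h)\,d\vartheta\le-\frac\pi{1+\delta}.
\]
Thus $\area(K|P)\ge\pi/(1+\delta)$. By \eqref{area}, every hyperplane $H\supset P$ has $T(K|H)\ge1-\delta$. As $T(K)\le1$, the body is $\delta$-flat.

Now suppose that $\mu_0:=\mu(0)>\delta$. Use the processes in \eqref{pinch} with $t=1-\delta$. On $[0,t]$ the curvatures lie in $[1/C,C]$, with $C=C(d,\Lambda,\delta)$. Hence $\theta\ge c$. Each $\mu_i=\kappa_i/f-1$ lies in $[0,\mu_0]$, and $a_i=(1+\mu_i)^{-p-1}$. Distinguishing whether $\mu_i\le\mu_0/2$ or not, we get
\[
\mu_0-\mu_i\ge\frac{\mu_0}2\big(a_i-(1+\delta/2)^{-p}\big).
\]
Together with \eqref{pinch}, this yields
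\[
\E[\xi(s)^\top a\,\xi(s)]\le C\varepsilon\quad\text{for }s\le t,\qquad\text{where }\varepsilon=\frac{2\eta}\delta+(1+\delta/2)^{-p}.
\]
So $X$ hardly moves in the direction $\xi(s)$. This in turn forces $\xi(s)$ to be nearly constant. Indeed, in It\^o form,
\[
d\xi=-\nu\,\xi^\top Aa^{1/2}dW-\tfrac12AaA\xi\,ds.
\]
Since $a$ and $A$ commute, $|AaA\xi|\le C(\xi^\top a\xi)^{1/2}$. Therefore
\[
\E|\xi(s)-\xi(0)|^2=2-2\,\E[\xi(0)^\top\xi(s)]\le C\sqrt\varepsilon.
\]
For $\varepsilon\le1$, the two estimates combine to give
\begin{equation}\label{confined}
\E\big[\langle\xi(0)^\top X\rangle(t)\big]\le C\sqrt\varepsilon.
\end{equation}

If the lemma were false, there would be counterexamples $K^k$ with $\eta_k\to0$ and $p_k\to\infty$. After translating and passing to a subsequence, the bodies converge to a $\Lambda$-regular body $K^\infty$, and the vectors $\xi(0)$ converge to a unit vector $\xi$. The martingales converge in law to a normalized martingale that stays in $K^\infty$ during $[0,1-\delta]$. By \eqref{confined}, its $\xi$-component is constant. Hence $T(K^\infty|\xi^\perp)\ge1-\delta$. By Lemma~\ref{L_basic}\ref{basic_3}, $K^k$ is then $\delta$-flat for large $k$, a contradiction.
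\end{proof}

It is convenient to pass to logarithmic time. Write $K[\tau]=K_{(1-e^{-\tau})T}$, a body with lifetime $e^{-\tau}T$.

\begin{proposition}\label{P_flat}
Let $d\ge3$, $\Lambda\ge1$ and $\delta\in(0,1/2)$. There is $k_0=k_0(d,\Lambda,\delta)$ such that, for every $\Lambda$-regular $K$, all but at most $k_0$ of the bodies $K[j]$, $j=0,1,2,\ldots$, are $\delta$-flat.
\end{proposition}

\begin{proof}
Take approximating flows. By Lemma~\ref{L_regular} they are $\Lambda'$-regular at all times, so $\mu\le n\Lambda'$. Let $\eta$ and $p_0$ be given by Lemma~\ref{L_stall} for $\Lambda'$ and $\delta$. Consider the time intervals
\[
\big[(1-e^{-j})T_p,\ (1-\delta e^{-j})T_p\big],\qquad j=0,1,2,\ldots
\]
Each time lies in at most $1+\log(1/\delta)$ of them. Since $\mu$ is nonincreasing, it drops by more than $\eta$ on at most $k_0=n\Lambda'(1+\log(1/\delta))/\eta$ of them. For $p\ge p_0$, the body at the start of every other interval is $\delta$-flat. Failing to be $\delta$-flat is an open condition by Lemma~\ref{L_basic}\ref{basic_3}, so the bound passes to the limit.
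\end{proof}

Define the planar deficit
\[
\beta_K(\tau)=1-\frac{\max_P\area(K[\tau]\,|\,P)}{\pi T(K[\tau])},
\]
where $P$ ranges over all planes. By \eqref{area}, it takes values in $[0,1]$.

\begin{proposition}\label{P_cesaro}
Let $d\ge2$, $\Lambda\ge1$ and $\varepsilon\in(0,1)$. There is $C=C(d,\Lambda,\varepsilon)$ such that every $\Lambda$-regular $K\subset\R^d$ satisfies
\[
\int_0^m\beta_K(\tau)\,d\tau\le\varepsilon m+C\qquad\text{for all }m\ge0.
\]
If $d=3$, then $\beta_K(\tau)\to0$ as $\tau\to\infty$.
\end{proposition}

\begin{proof}
For $d=2$ we have $\beta_K=0$ by \eqref{planar}. Let $d\ge3$, and suppose that $K[j]$ is $\delta$-flat with hyperplane $H$. The body $K'=K[j]\,|\,H$ is $\Lambda'$-regular. We claim that
\begin{equation}\label{restart}
\beta_K(j+\sigma)\le\beta_{K'}(\sigma)+4\delta e^\sigma,\qquad\sigma\ge0.
\end{equation}
To see this, scale so that $T(K[j])=1$. Let $T'=T(K')\in[1-2\delta,1]$ and $t=(1-e^{-\sigma})T'$. By Lemma~\ref{L_proj}, the body $(K[j])_t$ has a planar projection of area at least $\pi(1-\beta_{K'}(\sigma))e^{-\sigma}T'$. The flow reaches $K[j+\sigma]$ at most $2\delta$ time units later. By \eqref{area}, the area decreases by at most $2\pi\delta$ in the meantime. This proves \eqref{restart}.

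We now induct on $d$. Let $C'=C(d-1,\Lambda',\varepsilon/3)$. Choose an integer $\ell\ge3C'/\varepsilon$, and let $\delta=\varepsilon e^{-\ell}/12$. If $K[j]$ is $\delta$-flat, \eqref{restart} gives $\int_j^{j+\ell}\beta_K\le\varepsilon\ell$. By Proposition~\ref{P_flat}, this holds for all but at most $k_0$ multiples $j$ of $\ell$. The bound follows with $C=(k_0+1)\ell$.

If $d=3$, then $\beta_{K'}=0$. Thus \eqref{restart} and Proposition~\ref{P_flat} give $\limsup_\tau\beta_K(\tau)\le4e\delta$ for every $\delta$.
\end{proof}

\section{Round discs}\label{S_disc}

In this section we convert the area estimate into a statement about shape. An \emph{ancient flow} is a family of convex bodies $L(s)$, $s>0$, that contain the origin and satisfy $T(L(s))=s$ and $L(S)_{S-s}=L(s)$ for $s<S$.

\begin{proof}[Proof of Theorem~\ref{T_main}\ref{main_3}]
By Proposition~\ref{P_cesaro}, the averages over $[0,m]$ of
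\[
\tilde\beta(\tau)=\sum_{0\le j\le\tau}2^{-j}\beta_K(\tau-j)
\]
tend to zero. Hence $\tilde\beta\to0$ along a set of density one, and along all of $\R_+$ if $d=3$. Let $I$ be the corresponding set of times $t$.

Take any sequence $t_k\uparrow T$ in $I$, and set $\lambda_k^2=T-t_k$. By Lemmas~\ref{L_basic} and~\ref{L_regular}, along a subsequence the bodies $(K_{T-s\lambda_k^2}-x_*)/\lambda_k$ converge to an ancient flow $L(s)$ of $\Lambda'$-regular bodies. We will find a plane $P$ such that
\begin{equation}\label{disc}
L(s)\cap P=L(s)|P=\{\zeta\in P\colon|\zeta|^2\le s\},\qquad s>0.
\end{equation}
This suffices. Indeed, $L(1)$ is strictly convex, so \eqref{disc} places the origin in its interior. Both the sections and the projections of $\widehat K_{t_k}$ then converge to the unit disc of $P$.

{\it Step 1: the projection.} By the choice of $I$, for each $j$ there is a plane $P_j$ with $\area(L(e^j)|P_j)=\pi e^j$. By \eqref{area}, $\area(L(s)|P_j)=\pi s$ for all $s\le e^j$. A subsequential limit $P$ satisfies this for all $s$. Lemma~\ref{L_proj} and \eqref{planar} then show that $L(s)|P$ is itself an ancient flow.

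Its boundaries are limits of smooth curve shortening flows with locally uniform curvature bounds, so they form a smooth convex ancient solution. By \citet{DHS10}, every such compact solution is a shrinking circle or an Angenent oval. The ovals have unbounded eccentricity, and are excluded by regularity. Thus $L(s)|P$ is the disc in \eqref{disc}.

{\it Step 2: the section.} Identify $P$ with $\mathbb C$. For $S>0$, choose a Borel map $z_S$ into $P^\perp$ with $\sqrt Se^{i\vartheta}+z_S(\vartheta)\in L(S)$ for all $\vartheta$. Then $|z_S|\le C\sqrt S$. Let $s<S$ and $\zeta=\sqrt se^{i\vartheta}$. Rotation in $P$ from $\zeta$ is the martingale
\[
Y(r)=\sqrt{s+r}\,\exp\big(i\vartheta+iW(\log(1+r/s))\big),
\]
where $W$ is a scalar Brownian motion. Apply \eqref{lift} at time $S-s$, and expand $z_S$ in a Fourier series. We find that $L(s)$ contains the point
\[
\zeta+\sum_{k\in\mathbb Z}\hat z_S(k)e^{ik\vartheta}(s/S)^{k^2/2}=\zeta+\hat z_S(0)+B_S\zeta+O(S^{-3/2}).
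\]
Here the maps $B_S\colon P\to P^\perp$ are linear and uniformly bounded, and the error estimate is for fixed $s$. Letting $s\to0$ in the series shows that $\hat z_S(0)=0$. Letting $S\to\infty$ along a subsequence, we get a linear map $B$ with $\zeta+B\zeta\in L(s)$ whenever $|\zeta|^2=s$. These points bound an ellipse, whose area exceeds $\pi s$ unless $B=0$. Since $T(L(s))=s$, \eqref{planar} forces $B=0$. This proves \eqref{disc}.
\end{proof}

Discs in different planes reinforce each other. Given an ancient flow, let $Z$ be the closed cone generated by the unit vectors $e$ such that $\sqrt s\,e\in L(s)$ for all $s>0$.

\begin{lemma}\label{L_sector}
If $e_1,e_2\in Z$ are unit vectors at an angle of at most $2\pi/3$, then $Z$ contains the sector $\Sigma$ that they span.
\end{lemma}

\begin{proof}
Assume $e_1\ne e_2$. Let $\omega$ be the unit bisector, and set $k=\omega^\top e_1\ge1/2$. For $c\ge0$, define
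\[
\varphi_c(x)=|x|^2+2c\,\omega^\top x-1-2ck,\qquad\Omega_c=\{x\in\Sigma\colon\varphi_c(x)\le0\}.
\]
This set is bounded by two segments and a circular arc from $e_1$ to $e_2$. As $c$ decreases, it grows from the triangle $\Omega_\infty$ with vertices $0,e_1,e_2$ to the circular sector $\Omega_0$. Let $c_*\in[0,\infty]$ be the least $c$ such that $\sqrt s\,\Omega_c\subset L(s)$ for all $s$. It exists because $c=\infty$ qualifies. We must show that $c_*=0$, so suppose that $c_*>0$.

Let $m(c,\delta)$ be the positive root of $m^2+2cm=1+2ck+\delta$. Thus $m(c,\delta)\omega$ is the midpoint of the arc $\Sigma\cap\{\varphi_c=\delta\}$. Set $m(\infty,0)=k$. We claim that there are $c<c_*$ and $\delta>0$ with
\begin{equation}\label{apex}
m(c,\delta)\le\sqrt{1+\delta}\,m(c_*,0).
\end{equation}
If $c_*=\infty$, take $\delta=1$ and $c$ large. Otherwise let $m=m(c_*,0)$, so that $m<1\le2k$. Then $m(m+c_*)=1+c_*(2k-m)>1$, and therefore
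\[
\partial_\delta m(c_*,0)=\frac1{2(m+c_*)}<\frac m2.
\]
Hence \eqref{apex} holds strictly for $c=c_*$ and small $\delta$, and so also for slightly smaller $c$.

Start at a point $x\in\Sigma$ with $\varphi_c(x)=0$, and rotate in the plane of $\Sigma$ about the center $-c\omega$. Then $\varphi_c(X(r))=r$. Stop at the time $\sigma$ when $X$ hits $\partial\Sigma$, or at time $\delta$ if that comes first. If $X(\sigma)\in\partial\Sigma$, then $1\le|X(\sigma)|^2\le1+\sigma$, so $X(\sigma)\in L(1+\sigma)$.

Otherwise $X(\sigma)$ lies on the arc $\Sigma\cap\{\varphi_c=\delta\}$. The endpoints of this arc lie in $\sqrt{1+\delta}\,\Omega_{c_*}$, and by \eqref{apex} so does its midpoint. Along the arc, the inequality that defines this set is affine in $\omega^\top x$. Hence the whole arc lies in it, and again $X(\sigma)\in L(1+\sigma)$.

Lemma~\ref{L_basic}\ref{basic_1}, applied in $L(1+\delta)$, gives $x\in L(1)$. Thus $\Omega_c\subset L(1)$. By scaling, $\sqrt s\,\Omega_c\subset L(s)$ for all $s$, which contradicts the choice of $c_*$.
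\end{proof}

\begin{lemma}\label{L_cone}
If $Z$ contains a plane $P$, then $Z+P\subset Z$.
\end{lemma}

\begin{proof}
Let $\zeta+z\in Z$ with $\zeta\in P$ and $z\perp P$. If $\zeta\ne0$, choose $\eta\in P$ of length $|\zeta|/2$ at angle $2\pi/3$ to $\zeta$. The angle between $\eta$ and $\zeta+z$ is at most $2\pi/3$. Hence $\zeta+\eta+z\in Z$ by Lemma~\ref{L_sector}, and $|\zeta+\eta|^2=\frac34|\zeta|^2$. Iterating and using closedness, we get $z\in Z$. Another application of Lemma~\ref{L_sector} gives $z+P\subset Z$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C_sym}]
The group fixes $x_*$, so $x_*=0$. Every limit $L(s)$ in the proof of Theorem~\ref{T_main}\ref{main_3} is then invariant, and its cone $Z$ contains all images of $P$ under the group. By Lemma~\ref{L_cone}, $Z$ contains their span, which is $\R^d$. Thus $L(1)$ contains the unit ball. Each planar section of $L(1)$ has area at most $\pi$, so $L(1)$ equals the unit ball. For $d=3$, convergence at all times gives the expansion of $v$.
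\end{proof}

\section{Self-similar solutions}\label{S_shrinker}

It remains to prove Theorem~\ref{T_shrinker}. Sufficiency is contained in Example~\ref{E_N}.

\begin{proof}[Proof of necessity in Theorem~\ref{T_shrinker}]
Suppose $L_t=\sqrt{1-t}\,L$. The origin is an interior point by Lemma~\ref{L_C11}. Let $u$ be the square of the gauge function of $L$. Then $u\in C^{1,1}(\R^d)$ and $v=1-u$ on $L$. By scaling, $-u$ is a viscosity solution of \eqref{pde} on all of $\R^d$. Set $w=|x|^2-u$. We will show that $N=-w$ has the stated properties.

{\it Step 1: a linear inequality.} Let $x\ne0$ be a point of twice differentiability, and let $\eta\perp x$. The vector $e=\eta+\tau x$ with $\tau=w_\eta/(2u)$ is orthogonal to $\nabla u$. By \eqref{pde} and Euler's identities,
\[
0\ge w_{ee}=w_{\eta\eta}+2\tau^2(u+|x|^2).
\]
Hence
\begin{equation}\label{tangential}
w_{\eta\eta}(x)\le0\quad\text{for almost every $x$ and all $\eta\perp x$.}
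\end{equation}
This inequality is linear and rotation invariant, so it is inherited by smooth averages of $w$ over rotations. We may therefore restrict it to the circles and affine subspaces below, in the sense of distributions.

{\it Step 2: $w\le0$.} By Theorem~\ref{T_main}\ref{main_3}, $w$ vanishes on a plane $P$. Suppose the maximum $m$ of $w$ on the unit sphere is positive and is attained at $x$. Choose a unit vector $e\in P$ orthogonal to $x$, and set $\psi(s)=w(x\cos s+e\sin s)$. Then $\psi(0)=m$ and $\psi'(0)=0$, while \eqref{tangential} gives $\psi''+2\psi\le0$. Hence $\psi(s)\le m\cos(\sqrt2s)$ for $s\le\pi/\sqrt2$. At $s=\pi/2$ this says $w(e)<0$, a contradiction.

{\it Step 3: behavior at infinity.} Let $E\supset P$ be a maximal subspace on which $w$ vanishes. We may assume $E\ne\R^d$. Write $x=\zeta+z$ with $\zeta\in E$ and $z\in E^\perp$. Since $w\le0$ is $C^{1,1}$, we have $|w|\le C|z|^2$ and $|\nabla w|\le C|z|$.

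Fix $z$ and a plane in $E$, identified with $\mathbb C$. Set $\phi(\sigma,\vartheta)=w(e^{\sigma+i\vartheta}+z)$. By \eqref{tangential},
\[
\phi_{\vartheta\vartheta}+\phi_\sigma\le0.
\]
By Euler's identity, $|\phi_\sigma|=|2w-z^\top\nabla w|\le C|z|^2$. Hence $\phi_{\vartheta\vartheta}\le C|z|^2$, and by periodicity $|\phi_\vartheta|\le C|z|^2$.

The mean of $\phi$ over $\vartheta$ is bounded and nonincreasing in $\sigma$, so it converges. Any limit of translates of $\phi$ as $\sigma\to\infty$ satisfies the same inequality and has constant mean. It therefore solves $\phi_{\vartheta\vartheta}+\phi_\sigma=0$ for all $\sigma\in\R$. Being bounded, it is constant by Fourier expansion. Any two directions in $E$ lie in a common plane, so the constant does not depend on the plane. By the Lipschitz bounds,
\begin{equation}\label{farfield}
w(\zeta+z)\to w_0(z)\quad\text{as }|\zeta|\to\infty,
\end{equation}
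locally uniformly in $z$, for a continuous function $w_0\le0$ that is homogeneous of degree two.

The minimum of $\phi$ over $\vartheta$ is nonincreasing in $\sigma$ by the maximum principle. Hence $w(\zeta+z)\ge w_0(z)$. Moreover, for $\omega\in E^\perp$, taking $\eta=\omega-(z^\top\omega)\zeta/|\zeta|^2$ in \eqref{tangential} gives $w_{\omega\omega}\le C|\omega|^2|z|/|\zeta|$ when $|z|\le|\zeta|$. Thus $w_0$ is concave.

{\it Step 4: $w\le w_0$.} The set $\{w=0\}$ is the cone $Z$ of the ancient flow $\sqrt s\,L$. By Lemma~\ref{L_cone} and Step~3, it equals $E+Z_0$, where $Z_0=\{w_0=0\}$. The convex cone $Z_0$ contains no line, because $E$ is maximal. Hence there are vectors $b\in E^\perp$ with $b^\top z>0$ on $Z_0\setminus\{0\}$.

Fix such a $b$, and choose $\delta>0$ so small that the cone $\{b^\top z\le\delta|z|\}$ meets $Z_0$ only at the origin. On this cone, compactness, homogeneity and \eqref{farfield} give $w(\zeta+z)\le-c|z|^2$ for all $\zeta$. Off this cone, $w-b^\top z\le-\delta|z|$. So $w-b^\top z\to-\infty$ as $|z|\to\infty$, uniformly in $\zeta$. Together with \eqref{farfield}, this yields
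\[
\limsup_{|x|\to\infty}\big(w(x)-b^\top z\big)\le m(b):=\sup_z\big(w_0(z)-b^\top z\big)<\infty.
\]
For $\varepsilon>0$, the function $w-b^\top z+\varepsilon|x|^2$ has no local maximum. Indeed, at such a point $-u$ would be touched from above by a quadratic with Hessian $-2(1+\varepsilon)I$, in violation of \eqref{pde}. Applying this on large balls and letting $\varepsilon\to0$, we get
\[
w(\zeta+z)\le b^\top z+m(b)\quad\text{everywhere.}
\]
Now fix $z$ and a supergradient $b_0$ of $w_0$ at $z$. Then $m(b_0)=w_0(z)-b_0^\top z$ is finite, so $b_0^\top z'\ge0$ for all $z'\in Z_0$. The last display thus applies to $(1-\lambda)b_0+\lambda b$ for $\lambda\in(0,1)$. Using the convexity of $m$ and letting $\lambda\to0$, we obtain $w(\zeta+z)\le w_0(z)$.

Steps 3 and 4 show that $w(\zeta+z)=w_0(z)$. Hence $N=-w$ is nonnegative, convex, homogeneous of degree two, and vanishes on $P$. If $\partial L$ is $C^2$, then for any unit vector $e\in P$,
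\[
N(x)=\lim_{r\to\infty}r^2N(e+x/r)=\tfrac12x^\top\nabla^2N(e)\,x,
\]
so $N$ is a quadratic form.
\end{proof}

\end{document}
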